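\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem*{org}{Organization}
\newtheorem*{nota}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Dcal}{\mathcal{D}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\osc}{osc}

\title{Non-collapsed MCP and Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every ball in a non-collapsed MCP($K,N$) space, singular points included, is bi-Lipschitz to a subset of Hilbert space.
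The distortion grows at most like the square root of the logarithm of the inverse volume.
We deduce that such a space is uniformly rectifiable if it is compact, or if $K=0$ and the volume growth is Euclidean.
No upper curvature bound, non-branching condition or infinitesimal Hilbertianity is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \textit{measure contraction property} MCP($K,N$) \cite{Oh07,St06} is the weakest of the usual synthetic lower bounds on Ricci curvature.
It limits how fast a set loses mass when it is shrunk to a point along geodesics.
We call it \textit{non-collapsed} when the measure is the Hausdorff measure $\Hcal^N$.
Examples include complete Riemannian $N$-manifolds with $\mathrm{Ric}\ge K$, non-collapsed RCD and CD spaces, and convex bodies in $N$-dimensional normed spaces.

Fujioka and Tashiro \cite{FT26} described these spaces under an additional upper curvature bound, the Busemann convexity.
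They are then manifolds with boundary whose interior is locally almost isometric to Banach spaces.
Without an upper bound, the best known structure theorem is due to Li \cite{Li26}: the space is $N$-rectifiable.
Rectifiability discards a null set, and it puts no bound on the size or the distortion of the remaining pieces.

In this paper we show that the non-collapsed MCP alone controls the bi-Lipschitz geometry of the space at every point and every scale, with bounds that depend on the space only through its volume.

\subsection{Main results}

For a metric space $Y$, let $c_2(Y)$ be the infimum of the numbers $D$ for which some map $F:Y\to\ell^2$ satisfies
\[d(x,y)\le\|F(x)-F(y)\|\le Dd(x,y)\qquad(x,y\in Y).\]
Throughout, $1<N<\infty$ and $K\le0$.
The latter is no restriction, since MCP($K,N$) with $K>0$ implies MCP($0,N$).
We write $\omega_N$ for the normalizing constant of $\Hcal^N$, which is the volume of the Euclidean unit ball when $N$ is an integer.

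\begin{thm}\label{thm:main}
Let $X$ satisfy non-collapsed {\rm MCP($K,N$)}.
Let $o\in X$ and $R>0$, and put $v:=\Hcal^N(B(o,R))/(\omega_NR^N)$.
Then
\[c_2(B(o,R))\le C\sqrt{1+\log^+(1/v)},\]
where $C$ depends only on $N$ and a lower bound for $KR^2$.
\end{thm}

\begin{cor}\label{cor:avr}
Let $X$ satisfy non-collapsed {\rm MCP($0,N$)}, and suppose that
\[a:=\lim_{R\to\infty}\frac{\Hcal^N(B(o,R))}{\omega_NR^N}>0.\]
Then $c_2(X)\le C(N)\sqrt{1+\log(1/a)}$.
\end{cor}

\noindent To our knowledge, both statements are new even for Riemannian manifolds with a lower Ricci curvature bound.

\begin{rem}\label{rem:heis}
Non-collapsing cannot be dropped.
The Heisenberg group satisfies MCP($0,5$) \cite{Ju09}, and none of its balls embeds in Hilbert space; see \cite{ANT13}.
By Theorem \ref{thm:main}, a non-collapsed space contains no bi-Lipschitz copy of such a ball, not even inside a null set.
\end{rem}

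Theorem \ref{thm:main} is a special case of an estimate that holds in every MCP space.
For a measure $m$, define the \textit{volume ratio}
\[\theta(x,r):=\frac{m(B(x,r))}{r^N}.\]

\begin{thm}\label{thm:gen}
Let $(X,d,m)$ satisfy {\rm MCP($K,N$)}, and let $o\in X$, $R>0$ and $L\ge1$.
There is a $C\sqrt L$-Lipschitz map $F:B(o,R)\to\ell^2$ such that
\[\|F(x)-F(y)\|\ge d(x,y)\quad\text{whenever}\quad\theta(x,d(x,y))\le e^L\theta(o,R).\]
Here $C$ depends only on $N$ and a lower bound for $KR^2$.
\end{thm}

\begin{rem}
The order $\sqrt L$ in Theorem \ref{thm:gen} is optimal.
In the Heisenberg group with $N=5$, the condition on $x,y$ reads $d(x,y)\ge e^{-L}R$.
Hence $F$ embeds a rescaled ball of radius comparable to $e^L$ in the discrete Heisenberg group.
Such a ball requires distortion of order $\sqrt L$ by \cite{ANT13}.
\end{rem}

Our second theorem makes Li's rectifiability quantitative.
Uniform rectifiability means that a fixed fraction of every ball is covered by a single Lipschitz image of a subset of $\R^N$, with a fixed Lipschitz constant (see Section \ref{sec:ur}).

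\begin{thm}\label{thm:ur}
Let $X$ satisfy non-collapsed {\rm MCP($K,N$)}.
Suppose that $X$ is compact, or that $X$ is as in Corollary \ref{cor:avr}.
Then $N$ is an integer and $X$ is uniformly $N$-rectifiable.
In the first case the constants depend only on $N$ and on lower bounds for $K(\diam X)^2$ and $\Hcal^N(X)/(\diam X)^N$.
In the second case they depend only on $N$ and $a$.
\end{thm}

\noindent By Theorem \ref{thm:bhs} below, it follows that the balls of $X$ which are not Gromov--Hausdorff close to a ball of an $N$-dimensional Banach space satisfy a Carleson packing condition.

We do not recover the manifold structure of \cite{FT26} in this generality, and the target in Theorem \ref{thm:main} is infinite-dimensional.
These points are left open in Section \ref{sec:prob}.

\subsection{Related results and concepts}

\subsubsection*{Structure of MCP spaces}
Magnabosco--Mondino--Rossi \cite{MMR25} proved rectifiability of MCP($K,N$) spaces of finite $N$-density, assuming that tangent cones are unique almost everywhere.
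Fujioka--Tashiro verified this assumption for Busemann spaces, and Li \cite{Li26} removed it.
Our starting point is an observation in \cite[Section 5.2]{FT26}: if the volume ratio at $x$ is almost constant over a range of scales, then long geodesics from $x$ are almost dense in small balls around $x$.
In Riemannian geometry, this use of the Bishop--Gromov inequality appears in Perelman's work \cite{Pe94}.

\subsubsection*{Curvature and embeddings}
Bi-Lipschitz embeddings into Euclidean space have been constructed under sectional curvature conditions by Lang--Plaut \cite{LP01}, Eriksson-Bique \cite{EB18} and Zolotov \cite{Zo19}.
Under a lower Ricci bound, Cheeger--Colding \cite{CC97} obtained bi-H\"older charts near regular points.
The recent preprint \cite{OAI26} gives bi-Lipschitz charts at regular points of non-collapsed RCD spaces.
That conclusion is stronger than ours where it applies, but it concerns neither singular points nor Finsler-type spaces.

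\subsubsection*{Measured descent}
Krauthgamer--Lee--Mendel--Naor \cite{KLMN05} embed finite metric spaces by attaching to each point the scales at which its balls reach prescribed cardinalities.
We borrow this idea, with the volume ratio in place of the cardinality.
The volume ratio has bounded range in a non-collapsed space, so finitely many levels account for infinitely many scales.

\subsubsection*{Uniform rectifiability}
Hyde--Villa--Violo \cite{HVV24} proved uniform rectifiability of Ahlfors regular RCD spaces.
Azzam \cite{Az21} proved it for Ahlfors regular subsets of Euclidean space with a Poincar\'e inequality.
Proposition \ref{prop:flat} is a Hilbert space counterpart of Azzam's theorem.
Its proof follows Cheeger's approach to differentiation through asymptotically minimizing functions \cite{Ch99}, made quantitative by monotone energies as in \cite{Ch12}.
The final step uses the characterization of Bate--Hyde--Schul \cite{BHS23}.

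\subsection{Outline of the proofs}

Let $r=d(x,y)$, and suppose that $\theta(x,\cdot)$ is almost constant between $2r$ and a larger scale $s$.
Then a fixed proportion of the geodesics from $x$ to $B(x,s)$ pass close to $y$, however large $s/r$ is.
Consequently the function $(s-d(x,\cdot))_+$, suitably normalized in $L^2(m)$, distinguishes $x$ from $y$ (Lemma \ref{lem:see}).
For each level $\lambda$ we construct a Lipschitz function $\rho_\lambda$ that selects a scale at which $\theta(x,\cdot)$ is close to $\lambda$ (Lemma \ref{lem:scale}).
Taking $s=\rho_\lambda(x)$ gives one Lipschitz map for each level.
The orthogonal sum of $O(L)$ such maps proves Theorem \ref{thm:gen}.

For Theorem \ref{thm:ur}, we attach a seminorm on the Hilbert space to each dyadic cube.
It measures the least energy of a linear function, up to changes inside the cube.
Powers of these seminorms form a submartingale.
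Evaluating it at a Gaussian vector gives bounds that do not depend on the dimension of the target, so the seminorms are almost stationary on most cubes (Lemma \ref{lem:pack}).
On such cubes the image is close to a plane (Lemma \ref{lem:limit}).

\begin{org}
Section \ref{sec:pre} contains definitions and elementary consequences of the MCP.
Section \ref{sec:fact} states the results that we quote.
Theorems \ref{thm:gen} and \ref{thm:main} and Corollary \ref{cor:avr} are proved in Section \ref{sec:emb}, and Theorem \ref{thm:ur} in Section \ref{sec:rect}.
Section \ref{sec:prob} lists open questions.
\end{org}

\section{Preliminaries}\label{sec:pre}

\begin{nota}
Balls $B(x,r)$ are open.
A geodesic is a constant-speed shortest path $\gamma:[0,1]\to X$, and $e_t(\gamma):=\gamma_t:=\gamma(t)$.
For a Lipschitz function $u$ we put
\[\Lip u(x):=\limsup_{y\to x}\frac{|u(y)-u(x)|}{d(x,y)}.\]
This is an upper gradient of $u$: its integral along any rectifiable curve bounds the difference of the values of $u$ at the endpoints.
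\end{nota}

\subsection{Measure contraction property}

A \textit{metric measure space} is a complete separable geodesic space with a Borel measure that is positive and finite on balls.
Put $\kappa:=\sqrt{-K/(N-1)}$ and $\sn r:=\sinh(\kappa r)/\kappa$, with $\sn r:=r$ if $K=0$.
We use Ohta's definition, which allows geodesics to branch.

\begin{dfn}[\cite{Oh07}]
The space $(X,d,m)$ satisfies MCP($K,N$) if the following holds for every $x\in X$ and every Borel set $A$ with $0<m(A)<\infty$.
There is a probability measure $\Pi$ on geodesics starting at $x$ such that $(e_1)_\#\Pi=m|_A/m(A)$ and
\[(e_t)_\#\left(t\Big(\frac{\sn(t\,d(x,\gamma_1))}{\sn d(x,\gamma_1)}\Big)^{N-1}\Pi\right)\le\frac m{m(A)}\qquad(0\le t\le1).\]
\end{dfn}

Let $\sigma(r):=(r/\sn r)^{N-1}$.
This function is non-increasing, tends to $1$ as $r\to0$, and equals $1$ if $K=0$.
If $A\subset B(x,s)$, the inequality $\sn r\ge r$ gives
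\begin{equation}\label{eq:mcp}
(e_t)_\#\Pi\le\frac m{\sigma(s)\,t^N\,m(A)}\qquad(0<t\le1).
\end{equation}
For $A=B(x,s)$, the left side is a probability measure on $B(x,ts)$.
Hence
\begin{equation}\label{eq:bg}
\theta(x,r)\ge\sigma(s)\,\theta(x,s)\qquad(0<r\le s).
\end{equation}
In particular, $m$ is doubling on bounded scales and $X$ is proper.

We will also need a Morrey-type inequality.

\begin{lem}\label{lem:morrey}
Let $X$ satisfy {\rm MCP($K,N$)} and put $p:=2N$.
If $G$ is an upper gradient of a Borel function $u$, then
\[\osc_{B(z,r)}u\le8r\left(\frac1{\sigma(2r)\,m(B(z,r))}\int_{B(z,3r)}G^p\,dm\right)^{1/p}.\]
\end{lem}

\begin{proof}
Let $x\in A:=B(z,r)$ and take $\Pi$ for $x$ and $A$.
Its geodesics have length less than $2r$ and stay in $B(z,3r)$.
By H\"older's inequality and \eqref{eq:mcp},
\begin{align*}
\frac1{m(A)}\int_A|u-u(x)|\,dm
&\le2r\int_0^1\!\int G(\gamma_t)\,d\Pi\,dt\\
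&\le2r\int_0^1t^{-1/2}\,dt\left(\frac1{\sigma(2r)m(A)}\int_{B(z,3r)}G^p\,dm\right)^{1/p}.
\end{align*}
Apply this to two points of $A$ and add.
\end{proof}

\subsection{Uniform rectifiability}\label{sec:ur}

A complete metric space $X$ is \textit{Ahlfors $N$-regular} if $\Hcal^N(B(x,r))$ is comparable to $r^N$ for all $x$ and $r\le\diam X$.
Suppose that this holds with $N$ an integer.
Then $X$ is \textit{uniformly $N$-rectifiable} if there are $c,C>0$ with the following property.
Every ball $B(x,r)$ with $r<\diam X$ contains a set of measure at least $cr^N$ that is a $C$-Lipschitz image of a subset of an $r$-ball in $\R^N$.
This notion is invariant under bi-Lipschitz maps.

Let $r\,\xi(x,r)$ be the infimum of the Gromov--Hausdorff distances between $B(x,r)$ and the $r$-balls of $N$-dimensional normed spaces.
The space satisfies the \textit{bilateral weak geometric lemma} (BWGL) if for each $\epsilon>0$ there is $C_\epsilon$ such that
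\begin{equation}\label{eq:bwgl}
\int_0^R\Hcal^N\{x\in B(o,R)\mid\xi(x,r)>\epsilon\}\,\frac{dr}r\le C_\epsilon R^N
\end{equation}
for all $o\in X$ and $R<\diam X$.

\section{Facts}\label{sec:fact}

The embedding theorems use only the first of the following four results.

\begin{thm}[{\cite[2.10.19]{Fe69}}]\label{thm:dens}
If $\Hcal^N$ is finite on the balls of a separable metric space, then $\limsup_{r\to0}\Hcal^N(B(x,r))/r^N\le\omega_N$ for $\Hcal^N$-almost every $x$.
\end{thm}

The next statement is the finite-dimensionality part of Cheeger's differentiation theorem.

\begin{thm}[{\cite[Section 4]{Ch99}}]\label{thm:ch}
Let $(X,d,m)$ be complete and doubling, and let it satisfy a $(1,p)$-Poincar\'e inequality for some $p<\infty$.
There is $k_0$, depending only on the constants in these conditions, with the following property.
For any Lipschitz functions $f_1,\dots,f_k$ and almost every $x$, the seminorm $a\mapsto\Lip(\sum a_jf_j)(x)$ on $\R^k$ has a kernel of codimension at most $k_0$.
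\end{thm}

\begin{thm}[{\cite[Theorem 4.1]{HK12}}]\label{thm:hk}
A doubling metric space carries finitely many systems of dyadic cubes as follows.
Each system is a sequence of nested Borel partitions, indexed by $j\in\mathbb Z$.
A cube $Q$ of the $j$-th partition has size $\ell(Q):=\tau^j$, and there is $x_Q$ with
\[B(x_Q,C_1^{-1}\ell(Q))\subset Q\subset B(x_Q,C_1\ell(Q)).\]
Every ball $B(x,r)$ lies in a cube $Q$ of one of the systems with $r\le\ell(Q)\le C_1r$.
The number of systems, $\tau\in(0,1)$ and $C_1$ depend only on the doubling constant.
\end{thm}

\begin{thm}[\cite{BHS23}]\label{thm:bhs}
Let $N$ be an integer.
An Ahlfors $N$-regular metric space is uniformly $N$-rectifiable if and only if it satisfies the BWGL.
The constants in each condition are controlled by those in the other and by the regularity constant.
\end{thm}

\section{Embedding into Hilbert space}\label{sec:emb}

In this section, $(X,d,m)$ satisfies MCP($K,N$).
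After rescaling $d$ and $m$, we may assume in Theorem \ref{thm:gen} that $R=1$ and $m(B(o,1))=1$.
The letters $c,C$ denote positive constants that depend only on $N$ and the rescaled $K$.

Define $b$, $\delta$ and $A$ by
\[b:=\tfrac12\,12^{-N},\qquad e^{4\delta}=1+\tfrac b2,\qquad A:=N/\delta,\]
and fix $r_0\in(0,1]$ with $\sigma(4r_0)\ge e^{-\delta}$.
By \eqref{eq:bg},
\begin{equation}\label{eq:mono}
\theta(x,r)\ge e^{-\delta}\theta(x,s)\qquad(0<r\le s\le4r_0).
\end{equation}

\subsection{Separating two points}

We begin by counting the distance functions that separate a given pair.
The bound does not depend on the ratio $s/r$.

\begin{lem}\label{lem:see}
Let $r=d(x,y)>0$ and $2r\le s\le r_0$.
Suppose that $\theta(x,2r)\le e^{3\delta}\theta(x,s)$.
Then the set
\[S:=\{q\in B(x,s)\mid d(q,x)-d(q,y)\ge r/2\}\]
satisfies $m(S)\ge\frac b2\,m(B(x,s))$.
\end{lem}

\begin{proof}
We have $B(y,r/4)\subset B(x,2r)\subset B(y,3r)$.
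Since $e^{-\delta}\ge1/2$, \eqref{eq:mono} gives
\[m(B(y,r/4))\ge b\,m(B(y,3r))\ge b\,m(B(x,2r)).\]
Take $\Pi$ for $x$ and $B(x,s)$, and put $t:=2r/s$.
Almost surely $\gamma_t\in B(x,2r)$.
By \eqref{eq:mcp},
\[\Pi\{\gamma_t\notin B(y,r/4)\}\le\frac{e^\delta(1-b)\,m(B(x,2r))}{t^N\,m(B(x,s))}\le e^{4\delta}(1-b)\le1-\frac b2.\]
If $\gamma_t\in B(y,r/4)$, then $d(x,\gamma_t)>3r/4$, and so
\[d(\gamma_1,y)\le d(\gamma_1,x)-d(x,\gamma_t)+\frac r4\le d(\gamma_1,x)-\frac r2.\]
Thus $\gamma_1\in S$ with probability at least $b/2$.
The law of $\gamma_1$ is the normalized restriction of $m$ to $B(x,s)$, so the lemma follows.
\end{proof}

\subsection{Scale functions}

The scale at which $\theta(x,\cdot)$ crosses a given level need not depend continuously on $x$.
We therefore replace it by a Lipschitz envelope, at the cost of a small change of level.
For $\lambda>0$, put
\[\rho_\lambda(x):=\sup\big(\{0\}\cup\{u-A\,d(x,z)\mid z\in X,\ 0<u\le r_0,\ \theta(z,u)\ge\lambda\}\big).\]

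\begin{lem}\label{lem:scale}
The function $\rho=\rho_\lambda$ is $A$-Lipschitz with values in $[0,r_0]$.
Moreover:
\begin{enumerate}
\item if $0<s\le r_0$ and $\theta(x,s)\ge\lambda$, then $\rho(x)\ge s$;
\item if $\rho(x)>0$, then $\theta(x,\rho(x))\ge e^{-2\delta}\lambda$;
\item if $0<\rho(x)<r_0$, then $\theta(x,\rho(x))\le\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion and (1) follow from the definition.

For (2), let $0<s<\rho(x)$.
Choose $z$ and $u\le r_0$ with $\theta(z,u)\ge\lambda$ and $u-A\,d(x,z)>s$.
Then $u>s$ and $d(x,z)<u/A$.
For $u':=(1+1/A)u$ we have $B(z,u)\subset B(x,u')$, and hence
\[\theta(x,u')\ge(1+1/A)^{-N}\lambda\ge e^{-\delta}\lambda.\]
Now \eqref{eq:mono} gives $\theta(x,s)\ge e^{-2\delta}\lambda$.
Let $s\uparrow\rho(x)$.

For (3), let $\rho(x)<s\le r_0$.
By (1), $m(B(x,\rho(x)))\le m(B(x,s))<\lambda s^N$.
Let $s\downarrow\rho(x)$.
\end{proof}

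\subsection{The embedding}

Put $c_0:=e^{-\delta}2^{-N}\sigma(2)$.
If $x\in B(o,1)$, then $B(x,2)\supset B(o,1)$, so \eqref{eq:bg} gives
\begin{equation}\label{eq:low}
\theta(x,s)\ge e^\delta c_0\qquad(0<s\le r_0).
\end{equation}
For $\lambda\ge c_0$, $x\in X$ and $s>0$, define
\[T_\lambda(x,s):=\lambda^{-1/2}s^{-N/2}\,(s-d(x,\cdot))_+\in L^2(m),\]
and put $T_\lambda(x,0):=0$.
The map associated with the level $\lambda$ is
\[\Phi_\lambda(x):=\big(T_\lambda(x,\rho_\lambda(x)),\ \rho_\lambda(x)\big)\in L^2(m)\oplus\R.\]

\begin{prop}\label{prop:level}
Let $\lambda\ge c_0$.
The map $\Phi_\lambda$ is $C$-Lipschitz on $B(o,1)$.
If $x,y\in B(o,1)$ and $r=d(x,y)$ satisfy
\begin{equation}\label{eq:level}
0<2r\le r_0,\qquad\lambda\le\theta(x,2r)\le e^\delta\lambda,
\end{equation}
then $\|\Phi_\lambda(x)-\Phi_\lambda(y)\|\ge cr$.
\end{prop}

\begin{proof}
We drop the subscript $\lambda$.
Let $x\in B(o,1)$ with $s:=\rho(x)>0$.
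We first note that
\begin{equation}\label{eq:mass}
m(B(x,3s))\le C\lambda s^N.
\end{equation}
If $s<r_0$, this follows from Lemma \ref{lem:scale}(3) and \eqref{eq:mono}.
If $s=r_0$, it follows from $m(B(x,3s))\le m(B(o,4))\le C$ and $\lambda\ge c_0$.
In particular,
\begin{equation}\label{eq:norm}
\|\Phi(x)\|\le C\rho(x),
\end{equation}
which also holds when $\rho(x)=0$.

Let $y_1,y_2$ lie within distance $s$ of $x$, and let $s_1,s_2\in[s/2,3s/2]$.
The functions $T(y_1,s_1)$ and $T(y_2,s_2)$ vanish outside $B(x,3s)$.
They differ pointwise by at most $C\lambda^{-1/2}s^{-N/2}(d(y_1,y_2)+|s_1-s_2|)$.
By \eqref{eq:mass},
\begin{equation}\label{eq:tent}
\|T(y_1,s_1)-T(y_2,s_2)\|\le C\big(d(y_1,y_2)+|s_1-s_2|\big).
\end{equation}

We prove the Lipschitz bound for distinct $x,y\in B(o,1)$.
If $d(x,y)\le\rho(x)/(2A)$, then $|\rho(y)-\rho(x)|\le\rho(x)/2$, and \eqref{eq:tent} applies.
Otherwise $\rho(x)$ and $\rho(y)$ are both at most $3A\,d(x,y)$, and \eqref{eq:norm} applies.

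Now assume \eqref{eq:level} and put $s:=\rho(x)$.
By Lemma \ref{lem:scale}(1) and (2),
\[s\ge2r,\qquad\theta(x,s)\ge e^{-2\delta}\lambda\ge e^{-3\delta}\theta(x,2r).\]
Let $S$ be the set from Lemma \ref{lem:see}.
On $S$ we have $(s-d(y,\cdot))_+-(s-d(x,\cdot))_+\ge r/2$.
Therefore
\[\|T(x,s)-T(y,s)\|^2\ge\frac{m(S)}{\lambda s^N}\cdot\frac{r^2}4\ge\frac{b\,e^{-2\delta}}8\,r^2.\]
If $|\rho(x)-\rho(y)|>s/2$, the last coordinate of $\Phi$ separates $x$ and $y$ by at least $r$.
If not, \eqref{eq:tent} gives
\[cr\le\|T(x,\rho(x))-T(y,\rho(y))\|+C|\rho(x)-\rho(y)|\le C\|\Phi(x)-\Phi(y)\|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $\Lambda$ be the set of numbers $e^{j\delta}$, $j\in\mathbb Z$, that lie in $[c_0,e^{L+\delta}]$.
It has at most $CL$ elements.
Let $q_1,\dots,q_k$ be a maximal $(r_0/8)$-separated subset of $B(o,1)$.
By doubling, $k\le C$.
Define
\[F_0(x):=\big((\Phi_\lambda(x))_{\lambda\in\Lambda},\ d(q_1,x),\dots,d(q_k,x)\big).\]
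This map takes values in a separable Hilbert space.
By Proposition \ref{prop:level}, it is $C\sqrt L$-Lipschitz on $B(o,1)$.

Let $r=d(x,y)>0$, and suppose that $\theta(x,r)\le e^L$.
If $2r>r_0$, choose $q_j$ within $r_0/8$ of $x$.
Then $d(q_j,y)-d(q_j,x)\ge r-r_0/4\ge r/2$.
If $2r\le r_0$, then \eqref{eq:low} and \eqref{eq:mono} give
\[e^\delta c_0\le\theta(x,2r)\le e^{L+\delta},\]
so \eqref{eq:level} holds for some $\lambda\in\Lambda$.
In both cases $\|F_0(x)-F_0(y)\|\ge cr$, and we take $F:=F_0/c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:dens} and \eqref{eq:bg}, for almost every $x$ we have
\begin{equation}\label{eq:bishop}
\theta(x,r)\le\omega_N/\sigma(r)\qquad(r>0).
\end{equation}
These points are dense, and $x\mapsto\Hcal^N(B(x,r))$ is lower semicontinuous.
Hence \eqref{eq:bishop} holds for every $x$.
Since $\theta(o,R)=v\omega_N$, the condition in Theorem \ref{thm:gen} is satisfied by all pairs in $B(o,R)$ when
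\[L:=\max\Big\{1,\ \log\frac1{v\,\sigma(2R)}\Big\}.\]
The number $\sigma(2R)$ depends only on $N$ and $KR^2$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:avr}]
Here $\sigma\equiv1$.
By \eqref{eq:bg} and \eqref{eq:bishop}, every ball $B(o,R)$ has $a\le v\le1$.
Theorem \ref{thm:main} gives embeddings $F_R$ of these balls with the asserted distortion, and we may assume $F_R(o)=0$.
The kernels $\langle F_R(x),F_R(y)\rangle$ are locally uniformly Lipschitz.
Along a sequence $R\to\infty$ they converge to a positive semidefinite kernel on $X$, which defines the required embedding.
\end{proof}

\section{Uniform rectifiability}\label{sec:rect}

Theorem \ref{thm:ur} will follow from the next proposition, in which the MCP no longer appears.

\begin{prop}\label{prop:flat}
Let $(X,d,m)$ be a metric measure space with more than one point, and put $p:=2N$.
Suppose that there is $C_0$ such that, for all $x\in X$ and all finite $r\le\diam X$:
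\begin{enumerate}
\item $C_0^{-1}r^N\le m(B(x,r))\le C_0r^N$;
\item $\osc_{B(x,r)}u\le C_0r\big(r^{-N}\int_{B(x,3r)}G^p\,dm\big)^{1/p}$ whenever $G$ is an upper gradient of a Borel function $u$.
\end{enumerate}
Let $F$ map $X$ to a separable Hilbert space $H$, and suppose that the metric $d_F(x,y):=\|F(x)-F(y)\|$ satisfies $d\le d_F\le C_0d$.
Then $N$ is an integer and $(X,d_F)$ satisfies the BWGL, with constants depending only on $N$ and $C_0$.
\end{prop}

Until this is proved, $C$ depends only on $N$ and $C_0$ unless we say otherwise.
We use the cubes of Theorem \ref{thm:hk} whose size is at most a constant multiple of $\diam X$, so that $m(Q)$ is comparable to $\ell(Q)^N$.
Let $\Dcal_M(Q)$ denote the set of descendants of $Q$ that are $M$ generations below it.

\subsection{Energies of linear functions}

For $g\in H$, put $f_g:=\langle g,F\rangle$.
Call a Lipschitz function $w$ \textit{admissible} for $Q$ if its support is a compact subset of the interior of $Q$.
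Define
\[n_Q(g):=\inf_{w}\left(\frac1{m(Q)}\int_Q\big(\Lip(f_g+w)\big)^p\,dm\right)^{1/p},\]
where $w$ ranges over the admissible functions.
This is a seminorm on $H$, and $n_Q(g)\le C_0\|g\|$.

We may restrict the infimum to those $w$ with
\begin{equation}\label{eq:trunc}
|w|\le C\|g\|\,\ell(Q).
\end{equation}
Indeed, let $\chi$ be the nearest point projection of $\R$ onto $[\inf_Qf_g,\sup_Qf_g]$, and replace $w$ by $\chi(f_g+w)-\chi(f_g)$.
This does not enlarge the support, and it does not increase $\Lip(f_g+w)$ on $Q$.

If $w_{Q'}$ is admissible for each $Q'\in\Dcal_M(Q)$, then $\sum w_{Q'}$ is admissible for $Q$.
Near any point of $Q'$, this sum coincides with $w_{Q'}$.
Hence
\begin{equation}\label{eq:sub}
m(Q)\,n_Q(g)^p\le\sum_{Q'\in\Dcal_M(Q)}m(Q')\,n_{Q'}(g)^p.
\end{equation}

\begin{dfn}
A cube $Q$ is \textit{$(M,\eta)$-good} if
\[|n_{Q'}(g)-n_Q(g)|\le\eta\|g\|\]
for all $g\in H$ and all $Q'\in\Dcal_M(Q)$.
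Otherwise it is \textit{$(M,\eta)$-bad}.
\end{dfn}

\begin{lem}\label{lem:pack}
For every cube $Q_0$, the $(M,\eta)$-bad cubes among $Q_0$ and its descendants satisfy
\[\sum m(Q)\le C(N,C_0,M,\eta)\,m(Q_0).\]
\end{lem}

\begin{proof}
It suffices to treat a finite family of bad cubes.
For each of them choose $Q'\in\Dcal_M(Q)$ and a unit vector $e$ with $|n_{Q'}(e)-n_Q(e)|>\eta$.
Let $g$ be a standard Gaussian vector in the finite-dimensional span $H_0$ of these unit vectors.

Conditions (1) and (2) imply doubling and a $(1,p)$-Poincar\'e inequality, so Theorem \ref{thm:ch} applies.
Thus for almost every $x$ there is an orthogonal projection $P_x$ of $H_0$, of rank at most $k_0$, such that $\Lip f_h(x)\le C_0\|P_xh\|$ for all $h\in H_0$.
Put $Z_Q:=n_Q(g)^p$.
Taking $w=0$ and using Jensen's inequality, we obtain for every cube
\begin{equation}\label{eq:gauss}
\E Z_Q^2\le\frac1{m(Q)}\int_Q\E\big(\Lip f_g(x)\big)^{2p}\,dm(x)\le C.
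\end{equation}
This bound does not depend on $\dim H_0$.
Since $Z_Q\ge0$, \eqref{eq:sub} implies
\[\sum_{Q'\in\Dcal_M(Q)}m(Q')(Z_{Q'}-Z_Q)^2\le\sum_{Q'\in\Dcal_M(Q)}m(Q')Z_{Q'}^2-m(Q)Z_Q^2.\]
Take expectations and sum over $Q_0$ and its descendants.
The right side telescopes, so \eqref{eq:gauss} gives
\begin{equation}\label{eq:tele}
\sum_Q\ \sum_{Q'\in\Dcal_M(Q)}m(Q')\,\E(Z_{Q'}-Z_Q)^2\le CM\,m(Q_0).
\end{equation}

Now let $Q,Q',e$ be one of the chosen triples, and put $\Delta:=|n_{Q'}-n_Q|$.
For $t>0$, the triangle inequality for the two seminorms gives
\[t\eta\le\Delta(te)\le\Delta(g+te)+n_{Q'}(g)+n_Q(g).\]
By \eqref{eq:gauss}, the last two terms have bounded expectation.
We can therefore fix $t=t(N,C_0,\eta)$ such that $\E\Delta(g+te)\ge1$.
The law of $g+te$ has density $\exp(t\langle g,e\rangle-t^2/2)$ with respect to that of $g$, and this density has $L^2$ norm $\exp(t^2/2)$.
By the Cauchy--Schwarz inequality, $\E\Delta(g)^2\ge\exp(-t^2)$.
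Since $\Delta(g)^p\le|Z_{Q'}-Z_Q|$, we conclude that
\[\E(Z_{Q'}-Z_Q)^2\ge\exp(-pt^2).\]
Finally, $m(Q')\ge C^{-1}\tau^{MN}m(Q)$, so the lemma follows from \eqref{eq:tele}.
\end{proof}

\subsection{Flatness on good cubes}

For an integer $i\ge2$, let $\eta_i:=i^{-N-1}$, and let $M_i$ be the least integer with $\tau^{M_i}\le i^{-N-2}$.
Call a pair $(x,r)$ \textit{$i$-good} if $i^2r\le\diam X$ and there is an $(M_i,\eta_i)$-good cube $Q$ with
\[B(x,ir)\subset Q,\qquad\ell(Q)\le C_1ir.\]

\begin{lem}\label{lem:limit}
For each $i$, let $(X_i,d_i,m_i,F_i)$ satisfy the hypotheses of Proposition \ref{prop:flat} with the same $N$ and $C_0$, and let $(x_i,r_i)$ be $i$-good in $X_i$.
Then $N$ is an integer, and a subsequence of $(X_i,r_i^{-1}d_{F_i},x_i)$ converges to the Euclidean space $\R^N$ in the pointed Gromov--Hausdorff topology.
\end{lem}

\begin{proof}
Divide $d_i$ and $F_i$ by $r_i$, and $m_i$ by $r_i^N$.
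This preserves the hypotheses and the seminorms, so we may assume that $r_i=1$.
We may also assume that $F_i(x_i)=0$.
Let $Q_i$ be the good cube and put $n_i:=n_{Q_i}$.
Below, $Q'$ ranges over $\Dcal_{M_i}(Q_i)$.
We have
\begin{equation}\label{eq:sizes}
m_i(Q_i)\le Ci^N,\qquad\ell(Q')\le C\eta_i.
\end{equation}

\medskip\noindent\textit{Step 1: two estimates on $X_i$.}
Fix $s\ge1$ and let $g$ be a unit vector.
For each $Q'$ choose $w_{Q'}$ satisfying \eqref{eq:trunc} and attaining $n_{Q'}(g)$ up to $\eta_i$.
Put $u:=f_g+\sum w_{Q'}$.
Then $|u-f_g|\le C\eta_i$, and the average of $(\Lip u)^p$ over each $Q'$ is at most $(n_i(g)+2\eta_i)^p$.
For large $i$, the ball $B(x_i,3s)$ is covered by cubes $Q'$ contained in $B(x_i,4s)$.
Condition (2) therefore gives
\begin{equation}\label{eq:A}
\sup_{B(x_i,s)}|f_g|\le Cs\,\big(n_i(g)+\eta_i\big).
\end{equation}

Next let $\psi\in C_c^\infty(\R)$, let $g,a$ be arbitrary vectors, and put $\varphi(y):=\psi(\|y-a\|^2)$.
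The gradient $\nabla\varphi$ is bounded and Lipschitz.
In the rest of this step, constants may also depend on $\psi$ and on bounds for $\|g\|$ and $\|a\|$.
Since $\|F_i(x)\|\ge d_i(x,x_i)$, the function $\varphi\circ F_i$ is supported in a ball of bounded radius around $x_i$.
It is thus admissible for $Q_i$ when $i$ is large.
Put
\[g_{Q'}:=g+\nabla\varphi(F_i(x_{Q'})).\]
On $Q'$ we have $\Lip(f_g+\varphi\circ F_i-f_{g_{Q'}})\le C\eta_i$.
Choose $w_{Q'}$ attaining $n_{Q'}(g_{Q'})$ up to $\eta_i$, and use $\varphi\circ F_i+\sum w_{Q'}$ as a competitor for $n_i(g)$.
This yields
\[m_i(Q_i)\,n_i(g)^p\le\sum_{Q'}m_i(Q')\big(n_{Q'}(g_{Q'})+C\eta_i\big)^p.\]
As $Q_i$ is good, $n_{Q'}(g_{Q'})\le n_i(g+\nabla\varphi(F_i(x)))+C\eta_i$ for every $x\in Q'$.
Together with \eqref{eq:sizes}, we get
\begin{equation}\label{eq:B}
\int\Big(n_i\big(g+\nabla\varphi\circ F_i\big)^p-n_i(g)^p\Big)\,dm_i\ge-C\eta_i\,m_i(Q_i)\ge-\frac Ci.
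\end{equation}
The integrand is uniformly Lipschitz and has uniformly bounded support.

\medskip\noindent\textit{Step 2: passing to the limit.}
Along a subsequence, $(X_i,d_i,m_i,x_i)$ converges in the pointed measured Gromov--Hausdorff sense to a proper space $(Y,d,\mu,y_0)$.
The measure $\mu$ satisfies condition (1) for all radii, so $Y$ has Hausdorff dimension $N$.

Fix a non-principal ultrafilter on this subsequence, and let $H_\infty$ be the ultraproduct of the target Hilbert spaces.
The maps $F_i$ induce a bi-Lipschitz embedding $F_\infty:Y\to H_\infty$ with $F_\infty(y_0)=0$.
Its image $Z$ is closed.
The seminorms $n_i$ induce a continuous seminorm $n$ on $H_\infty$.
The estimates \eqref{eq:A} and \eqref{eq:B} pass to the limit.
The first shows that
\begin{equation}\label{eq:A'}
n(g)=0\quad\Longrightarrow\quad g\perp Z.
\end{equation}
The second, applied to $t\psi$, shows that for all $g,a\in H_\infty$ and $t\in\R$,
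\begin{equation}\label{eq:B'}
\int\Big(n\big(g+t\nabla\varphi\circ F_\infty\big)^p-n(g)^p\Big)\,d\mu\ge0.
\end{equation}

\medskip\noindent\textit{Step 3: the set $Z$ is a linear subspace.}
Let $g$ be a point of differentiability of $n$ with $n(g)>0$, and put $e:=\nabla n(g)$.
The left side of \eqref{eq:B'} has a minimum at $t=0$.
Differentiating there gives $\int\langle e,\nabla\varphi\circ F_\infty\rangle\,d\mu=0$.
This says that the function
\[U(a):=\int\psi\big(\|F_\infty(y)-a\|^2\big)\,d\mu(y)\]
has zero derivative in the direction $e$ at every $a$.
Take $\psi\ge0$ with $\psi(0)>0$ and with arbitrarily small support.
If $a\in Z$, then $U(a+te)=U(a)>0$ for all $t$, so $a+te$ is arbitrarily close to $Z$.
Hence $Z+\R e=Z$.
Let $W$ be the closed linear span of all such vectors $e$.
Since $0\in Z$ and $Z$ is closed, $W\subset Z$.

Let $g\perp W$.
A continuous convex function on a Hilbert space is Fr\'echet differentiable on a dense set \cite{As68}, so there are points of differentiability $g_k\to g$.
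For each $k$, either $n(g_k)=0$ or
\[n(g_k)=\langle\nabla n(g_k),g_k\rangle=\langle\nabla n(g_k),g_k-g\rangle\le C_0\|g_k-g\|.\]
Thus $n(g)=0$, and $g\perp Z$ by \eqref{eq:A'}.
This proves $Z=W$.

The space $W$ is bi-Lipschitz to $Y$.
It is therefore locally compact and has Hausdorff dimension $N$, so it is a Euclidean space of dimension $N$.
Finally, along the ultrafilter the metrics $d_{F_i}$ converge uniformly on bounded sets to $d_{F_\infty}$.
This gives the required subsequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Fix $i$, $o\in X$ and a finite $R\le\diam X$.
To each pair $(x,r)$ with $x\in B(o,R)$ and $r\le R/i^2$, assign a cube $Q\supset B(x,ir)$ with $ir\le\ell(Q)\le C_1ir$.
If the pair is not $i$-good, then $Q$ is $(M_i,\eta_i)$-bad.
The pairs assigned to a given $Q$ lie in $Q\times[\ell(Q)/(C_1i),\ell(Q)/i]$, a set of $(dm\,dr/r)$-measure at most $Cm(Q)$.
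All the assigned cubes descend from a bounded number of cubes of size comparable to $R$.
The radii between $R/i^2$ and $R$ contribute at most $2m(B(o,R))\log i$.
By Lemma \ref{lem:pack},
\begin{equation}\label{eq:carl}
\int_0^Rm\{x\in B(o,R)\mid(x,r)\text{ is not $i$-good}\}\,\frac{dr}r\le C(N,C_0,i)\,R^N.
\end{equation}
In particular, $i$-good pairs exist for every $i$, and Lemma \ref{lem:limit} shows that $N$ is an integer.

Let $\epsilon>0$.
There is $i=i(N,C_0,\epsilon)$ such that every $i$-good pair satisfies $\xi(x,r)\le\epsilon$ for the metric $d_F$.
Otherwise, choosing a counterexample for each $i$ would contradict Lemma \ref{lem:limit}.
The metrics $d$ and $d_F$ are comparable, and $m$ is comparable to the Hausdorff measure of $d_F$.
Hence \eqref{eq:carl} implies \eqref{eq:bwgl} for $(X,d_F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ur}]
In both cases, \eqref{eq:bg} and \eqref{eq:bishop} give condition (1) of Proposition \ref{prop:flat}, and Lemma \ref{lem:morrey} then gives condition (2).
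If $X$ is compact, the map $F$ is provided by Theorem \ref{thm:main} with $R=2\diam X$.
In the other case it is provided by Corollary \ref{cor:avr}.
The resulting constant $C_0$ depends only on the quantities listed in the theorem.
By Proposition \ref{prop:flat} and Theorem \ref{thm:bhs}, $(X,d_F)$ is uniformly $N$-rectifiable.
So is $(X,d)$, by bi-Lipschitz invariance.
\end{proof}

\section{Problems}\label{sec:prob}

The set $S$ in Lemma \ref{lem:see} has definite measure, but it may change as the pair $x,y$ approaches the diagonal.
For this reason our proof does not select finitely many distance functions that work for all pairs.

\begin{ques}
Can $\ell^2$ in Theorem \ref{thm:main} be replaced by a Euclidean space whose dimension depends only on $N$, $KR^2$ and $v$?
\end{ques}

The example showing that Theorem \ref{thm:gen} is sharp is collapsed, so it says nothing about the sharpness of Theorem \ref{thm:main}.

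\begin{ques}
For Riemannian manifolds with $\mathrm{Ric}\ge0$, must the bound in Corollary \ref{cor:avr} depend on $a$?
If so, is the order $\sqrt{\log(1/a)}$ optimal?
\end{ques}

Finally, Theorem \ref{thm:ur} gives flatness at most locations and scales, whereas the Busemann convexity in \cite{FT26} gives it at every interior point.
We do not know whether an almost maximal volume can take over this role.

\begin{ques}
Let $X$ satisfy non-collapsed MCP($K,N$).
Is the set of manifold points of $X$ of full measure?
If $K=0$ and $a=1$, is $X$ a Banach space?
\end{ques}

\begin{thebibliography}{99}

\bibitem{As68} E. Asplund, Fr\'echet differentiability of convex functions, \textit{Acta Math.} \textbf{121} (1968), 31--47.

\bibitem{ANT13} T. Austin, A. Naor and R. Tessera, Sharp quantitative nonembeddability of the Heisenberg group into superreflexive Banach spaces, \textit{Groups Geom. Dyn.} \textbf{7} (2013), 497--522.

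\bibitem{Az21} J. Azzam, Poincar\'e inequalities and uniform rectifiability, \textit{Rev. Mat. Iberoam.} \textbf{37} (2021).

\bibitem{BHS23} D. Bate, M. Hyde and R. Schul, Uniformly rectifiable metric spaces, arXiv:2306.12933.

\bibitem{Ch99} J. Cheeger, Differentiability of Lipschitz functions on metric measure spaces, \textit{Geom. Funct. Anal.} \textbf{9} (1999), 428--517.

\bibitem{Ch12} J. Cheeger, Quantitative differentiation: a general formulation, \textit{Comm. Pure Appl. Math.} \textbf{65} (2012), 1641--1670.

\bibitem{CC97} J. Cheeger and T. H. Colding, On the structure of spaces with Ricci curvature bounded below. I, \textit{J. Differential Geom.} \textbf{46} (1997), 406--480.

\bibitem{EB18} S. Eriksson-Bique, Quantitative bi-Lipschitz embeddings of bounded-curvature manifolds and orbifolds, \textit{Geom. Topol.} \textbf{22} (2018), 1961--2026.

\bibitem{Fe69} H. Federer, \textit{Geometric measure theory}, Springer, 1969.

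\bibitem{FT26} T. Fujioka and K. Tashiro, Busemann and MCP, arXiv:2602.05740.

\bibitem{HVV24} M. Hyde, M. Villa and I. Y. Violo, Ricci curvature bounded below and uniform rectifiability, \textit{Ann. Fenn. Math.} \textbf{49} (2024).

\bibitem{HK12} T. Hyt\"onen and A. Kairema, Systems of dyadic cubes in a doubling metric space, \textit{Colloq. Math.} \textbf{126} (2012), 1--33.

\bibitem{Ju09} N. Juillet, Geometric inequalities and generalized Ricci bounds in the Heisenberg group, \textit{Int. Math. Res. Not.} (2009), 2347--2373.

\bibitem{KLMN05} R. Krauthgamer, J. R. Lee, M. Mendel and A. Naor, Measured descent: a new embedding method for finite metrics, \textit{Geom. Funct. Anal.} \textbf{15} (2005), 839--858.

\bibitem{LP01} U. Lang and C. Plaut, Bilipschitz embeddings of metric spaces into space forms, \textit{Geom. Dedicata} \textbf{87} (2001), 285--307.

\bibitem{Li26} S. Li, The measure contraction property and rectifiability, arXiv:2610.39083.

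\bibitem{MMR25} M. Magnabosco, A. Mondino and T. Rossi, On the rectifiability of CD($K,N$) and MCP($K,N$) spaces with unique tangents, arXiv:2505.01151.

\bibitem{Oh07} S. Ohta, On the measure contraction property of metric measure spaces, \textit{Comment. Math. Helv.} \textbf{82} (2007), 805--828.

\bibitem{OAI26} OpenAI, Bi-Lipschitz coordinates at regular points of noncollapsed RCD spaces, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Pe94} G. Perelman, Manifolds of positive Ricci curvature with almost maximal volume, \textit{J. Amer. Math. Soc.} \textbf{7} (1994), 299--305.

\bibitem{St06} K.-T. Sturm, On the geometry of metric measure spaces. II, \textit{Acta Math.} \textbf{196} (2006), 133--177.

\bibitem{Zo19} V. Zolotov, Bi-Lipschitz embeddings of SRA-free spaces into Euclidean spaces, preprint, 2019.

\end{thebibliography}

\end{document}
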